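# Hyperbolic groups have finite complete rewriting systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every word-hyperbolic group has a finite complete rewriting system. So does every finitely generated torsion-free group that is hyperbolic relative to subgroups with such systems, and in particular every limit group. A separate short argument settles the remaining case of the same question for compact 3-manifold groups.

## 1. Introduction

A *finite complete rewriting system* (FCRS) for a group $G$ consists of a finite monoid generating set and finitely many rules $u\to v$, valid in $G$, such that:

- no word can be rewritten forever;
- each element of $G$ is represented by exactly one irreducible word.

An FCRS solves the word problem. By Squier's theorem [SOK], its critical pairs also give a coherent presentation, which describes the actions of $G$ on categories. Yudin [Yu] extended this method by means of decreasing diagrams, noting that Knuth–Bendix completion may never finish. The underlying question is which groups have an FCRS at all.

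Gray and Linton [GL] list four key open cases. Three of them are the following; the fourth concerns one-relator groups.

1. Does every hyperbolic group have an FCRS? [DDM, Problem 2.6]
2. Does every limit group have one? [DDM, Problem 2.7]
3. Does every finitely generated 3-manifold group have one? (See [HS].)

**Previous results.** Dehn's algorithm does not answer the first question, since it is confluent in general only on words representing the identity. Positive answers were known for surface groups [LC, He] and for closed geometric 3-manifolds ([HS], with [Ag]). The strongest results I know are those of [GL], which give an FCRS for:

- hyperbolic groups that are locally quasiconvex and virtually compact special, and more generally finitely generated virtually free-by-cyclic groups;
- limit groups not containing $\mathbb Z^3$;
- $\pi_1(M)*\mathbb Z$ for every compact 3-manifold $M$.

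They also reduce the third question to closed graph manifolds.

**New results.** We answer all three questions.

**Theorem A.** *Every hyperbolic group has an FCRS. One can take the alphabet to be the nontrivial elements of a ball, every left side to have length 2, and every right side to have length at most 3.*

**Theorem B.** *Let $G$ be finitely generated, torsion-free, and hyperbolic relative to subgroups $P_1,\dots,P_k$. If each $P_i$ has an FCRS, then so does $G$.*

**Theorem C.** *The fundamental group of every compact 3-manifold has an FCRS.*

Having an FCRS is preserved by free products, by taking the union of the systems. It also passes to finite-index overgroups and holds for polycyclic groups [GS]. Theorem B therefore applies to all limit groups, which are hyperbolic relative to finitely generated abelian groups [Al, Da]. It also applies to fundamental groups of complete finite-volume manifolds of pinched negative curvature [Fa].

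By Theorem A and [Yu, §6], an action of a hyperbolic group on a category is specified by one functor per letter and one natural isomorphism per rule. There is one coherence equation for each three-letter word $abc$ with both $ab$ and $bc$ reducible.

**The idea.** The beginning of the preferred geodesic from $g$ to $h$ can depend on the exact position of a very distant $h$. This prevents a local test for normality. However, as in Cannon's work on cone types [Ca], only finitely much information about $h$ passes through any point $p$ of the geodesic. We replace $p$ by a nearby element, usually off the geodesic, which looks exactly like $h$ from behind $p$. Paths through these stand-ins can be recognized locally. The main work is to prove that rewriting terminates in every order.

Sections 2–4 prove Theorem A from the definition of hyperbolicity. Sections 5 and 6 prove Theorem B. Section 7, which is independent of them, proves Theorem C.

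## 2. Hyperbolic graphs

Let $X$ be a connected graph with path metric $d$. All points are vertices, and balls are closed. Put
$$(u|w)_p=\tfrac12\big(d(p,u)+d(p,w)-d(u,w)\big).$$
This is 1-Lipschitz in each of its three arguments, and
$$(u|w)_p+(u|p)_w=d(p,w),\qquad (u|w)_p\ge d(p,u)-d(u,w).\tag{2.1}$$

Assume $X$ is hyperbolic, and fix an integer $\delta\ge1$ with the following standard properties [BH, III.H.1].

**(H1)** $(u|w)_p\ge\min\{(u|v)_p,(v|w)_p\}-\delta$.

**(H2)** Every geodesic from $u$ to $w$ has a vertex within $(u|w)_p+\delta$ of $p$.

Applying (H1) twice gives:

**(H3)** If $(u|w)_p\le k$ and $(u|u')_p,\ (w|w')_p>k+2\delta$, then $(u'|w')_p\le k+2\delta$.

**Lemma 2.1.** *Suppose $d(\cdot,w)-d(\cdot,w')$ is constant on $B(p,4\delta)$. If $(v|w)_p\le\delta$, then $(v|w')_p\le3\delta$.*

*Proof.* Suppose $(v|w')_p>3\delta$. Then $d(p,w')\ge s:=3\delta+1$. Let $q$ be at distance $s$ from $p$ on a geodesic to $w'$. The hypothesis gives $d(q,w)=d(p,w)-s$, so $(w'|q)_p=(q|w)_p=s$. Applying (H1) twice gives $(v|w)_p>\delta$. ∎

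Given an integer $C\ge10\delta$, call a sequence $u_0,\dots,u_n$ *straight* if consecutive points are at least $10C$ apart and $(u_{i-1}|u_{i+1})_{u_i}\le2C$ for $0<i<n$. The reverse of a straight sequence is straight.

**Lemma 2.2.** *In a straight sequence, for $1\le j\le n$,*
$$d(u_0,u_j)\ge d(u_0,u_{j-1})+d(u_{j-1},u_j)-6C,\qquad (u_0|u_{j-1})_{u_j}\ge d(u_{j-1},u_j)-3C.$$

*Proof.* Each inequality is equivalent to $(u_0|u_j)_{u_{j-1}}\le3C$, which is trivial for $j=1$. If it holds for $j<n$, then $(u_0|u_{j-1})_{u_j}\ge7C$. Since $(u_{j-1}|u_{j+1})_{u_j}\le2C$, (H1) gives $(u_0|u_{j+1})_{u_j}\le2C+\delta\le3C$. ∎

## 3. A termination theorem

Let $\mathcal V$ be a family of nonempty sets of vertices of $X$, called *cells*. For Theorem A the cells will be single vertices. Fix an integer $C\ge10\delta$ and put $L=100C$.

A *routing* is a map $\nu:\mathcal V\times\mathcal V\to\mathcal V$ satisfying three conditions. The first is

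**(R0)** $\nu(g,g)=g$ and $\nu(g,\nu(g,h))=\nu(g,h)$.

In addition, whenever $m=\nu(g,h)\ne h$, there must be a vertex $p$, the *marker* of $(g,h)$, such that:

**(R1)** $d(p,m)\le C$, $d(p,g)\ge8L$, $d(p,h)\ge L$, and $(u|w)_p\le C$ for all $u\in g$, $w\in h$.

**(R2)** $\nu(a,m)=\nu(a,h)$ for every cell $a$ such that $d(p,a)\ge15L$ and $(u|v)_p\ge3L$ for some $u\in a$, $v\in g$.

Condition (R2) says that $m$ is a stand-in for $h$ when seen from far behind $p$. By (R1), (2.1) and (H3),
$$(u|w)_p\le C+2\delta\quad\text{whenever } d(u,g)\le 4C\text{ and } d(w,h)\le4C.\tag{3.1}$$
Condition (R1) also gives $m\ne g$ and
$$d(m,h)\le d(g,h)-8L+3C.\tag{3.2}$$

An *edge* is an ordered pair of distinct cells $(g,h)$ with $\nu(g,h)=h$. A *path* is a sequence of cells whose consecutive pairs are edges. The *route* from $g$ to $h$ is defined by $g_0=g$ and $g_{i+1}=\nu(g_i,h)$, stopping at $h$. It is finite by (3.2) and is a path by (R0).

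A path $(x,y,z)$ is *reducible* if $\nu(x,z)\ne y$. A *move centred at $y$* replaces such a subpath by the route from $x$ to $z$. A path is *irreducible* if no move applies to it.

**Theorem 3.1.** *For any routing, every irreducible path is the route between its endpoints, and there is no infinite sequence of moves.*

### Irreducible paths

Let $x_0,\dots,x_n$ be irreducible, with $n\ge2$. For $0<i<n$ let $p_i$ be the marker of $(x_{i-1},x_{i+1})$, and let $p_0$ be any point of $x_0$. By (R1) and (3.1), the sequence $p_0,\dots,p_{n-1}$ is straight, with steps of length at least $8L-C$. For $2\le j<n$, Lemma 2.2 gives
$$d(p_0,p_j)\ge16L-8C,\qquad (p_0|p_{j-1})_{p_j}\ge8L-4C.$$
Since $p_0\in x_0$ was arbitrary and $d(p_{j-1},x_{j-1})\le C$, (R2) gives $\nu(x_0,x_j)=\nu(x_0,x_{j+1})$. Hence
$$\nu(x_0,x_n)=\nu(x_0,x_2)=x_1.$$
In particular $x_0\ne x_n$. Applying this to every suffix shows that the path is the route.

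### Termination

**Step 1: a length that never increases.** A *tracing* of a path $x_0,\dots,x_n$ is a sequence of vertices $u_0,\dots,u_n$ with $d(u_i,x_i)\le4C$. Its *sides* are its consecutive pairs, and its length is $\sum d(u_{i-1},u_i)$. Let $\Lambda$ be the least length of a tracing of the path.

Consider a move on $(x,y,z)$. It deletes the term $y$. If $x=z$, it also deletes the term $z$. Otherwise it inserts the interior terms, if any, of the route $x=m_0,m_1,\dots,m_k=z$.

We carry a tracing through the move as follows. First delete the points of the deleted terms. Let $v_0$ and $u_z$ be the points of $x$ and $z$. For $i=1,\dots,k-1$ in turn, choose $v_i$ on a geodesic from $v_{i-1}$ to $u_z$, within $2C$ of the marker of $(m_{i-1},z)$. This is possible by (3.1) and (H2). Then
$$d(v_i,m_i)\le3C,\qquad d(v_{i-1},v_i)\ge8L-6C,\qquad d(v_i,u_z)\ge L-6C.\tag{3.3}$$
Use $v_i$ as the point of $m_i$. Deletions do not increase length, and these insertions preserve it. So moves do not increase $\Lambda$.

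**Step 2: straightness.** Suppose there is an infinite sequence of moves. After discarding finitely many, we may assume that $\Lambda$ is constant. Choose a shortest tracing of the first path and carry it through all the moves. Every resulting tracing is shortest, and every deletion preserves length. Call the terms of the first path *old* and all terms inserted later *new*.

*Every side with a new endpoint has length at least $L-6C$.* For sides created by insertion this is (3.3). A deletion of interior points merges consecutive sides into one whose length is their sum, so it preserves the property. A deletion at the end of the path removes two sides of length zero, whose endpoints must therefore be old. This also shows that the first and last terms are always old.

*At a new term, $(u_{i-1}|u_{i+1})_{u_i}<C$.* Otherwise let $q$ be at distance $C$ from $u_i$ on a geodesic to $u_{i-1}$. By (H1), $(q|u_{i+1})_{u_i}\ge C-\delta$. Replacing $u_i$ by $q$ reduces the length by at least $2(C-\delta)$. The result is still a tracing, because $d(u_i,x_i)\le3C$. This contradicts minimality.

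**Step 3: fixing the ends.** There are finitely many old terms, so eventually none is deleted. The old terms then cut the path into blocks, and each move takes place within one block. Some block undergoes infinitely many moves. By Step 2, its tracing is always straight and its number of terms is bounded.

Take the least position in this block at which infinitely many moves are centred. Discard finitely many moves and an initial part of the block. We obtain an infinite sequence of moves on paths $x_0,\dots,x_n$, with $n$ varying, such that:

- the cell $a=x_0$ and the points $u_0$ and $w=u_n$ are fixed;
- the tracing is always straight;
- infinitely many moves are centred at $x_1$.

Put $\beta(v)=d(v,w)$. Lemma 2.2 for the reversed tracing gives
$$\beta(u_{j-1})-\beta(u_j)\ge d(u_{j-1},u_j)-6C>0.\tag{3.4}$$

**Step 4: the point $u_1$ stays far from $a$.** We claim that from some time on
$$\beta(u)-\beta(u_1)\ge8L-6C\quad\text{for all }u\in a.\tag{3.5}$$
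A move centred at $x_1$ that inserts nothing strictly decreases $\beta(u_1)$. Moves centred elsewhere leave $u_1$ unchanged. So some move centred at $x_1$ inserts a term, and it suffices to prove (3.5) immediately after each such move.

At that moment $u_1$ is within $2C$ of the marker $p$ of a pair $(a,z)$, and $u_2$ lies on a geodesic from $u_1$ to $u_z$. Thus $(u_2|u_z)_{u_1}\ge L-6C$. Lemma 2.2 gives $(u_2|w)_{u_1}\ge L-9C$. Hence $(u_z|w)_p\ge L-12C$.

For $u\in a$ we have $(u|u_z)_p\le C+2\delta$ by (3.1), so (H1) gives $(u|w)_p\le2C$. Therefore
$$\beta(u)\ge d(u,p)+\beta(p)-4C\ge8L+\beta(u_1)-6C,$$
which is (3.5). From now on we assume that (3.5) always holds.

**Step 5: counting colour changes.** Give each term $x_j$, $j\ge1$, the *colour* $\nu(a,x_j)$. We claim that every term inserted by a move on $(x,y,z)$ has the colour of $z$.

Let the inserted term be $x_j$ in the path after the move, so that $x_j=\nu(x_{j-1},z)$. If $j=1$, the claim is (R0). If $j\ge2$, let $p$ be the marker of $(x_{j-1},z)$, which is within $2C$ of $u_j$. By (3.3)–(3.5), every $u\in a$ satisfies
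$$d(u,p)\ge\beta(u)-\beta(u_j)-2C\ge(8L-6C)+(8L-12C)-2C\ge15L.$$
Lemma 2.2 gives $(u_0|u_{j-1})_{u_j}\ge8L-9C$. Hence $(u|v)_p\ge8L-19C\ge3L$ for some $u\in a$ and $v\in x_{j-1}$. Now (R2) proves the claim.

So a move changes the sequence of colours only by deleting entries and repeating an entry in place. It cannot increase the number of $j\ge1$ for which $x_j$ and $x_{j+1}$ have different colours.

A move centred at $x_1$ strictly decreases this number. Indeed, it deletes the first entry, and reducibility says that $\nu(a,x_1)=x_1\ne\nu(a,x_2)$. There are infinitely many such moves, a contradiction. ∎

## 4. Rewriting systems, and the proof of Theorem A

**Proposition 4.1.** *Let $G$ act transitively on $\mathcal V$, and let $\nu$ be an equivariant routing. Suppose that $G$ acts freely on edges, and that there are finitely many orbits of edges and of reducible paths $(x,y,z)$. If the stabilizer $P$ of a cell $o$ has an FCRS, then so does $G$.*

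*Proof.* Let $(A,R)$ be an FCRS for $P$. Choose a finite set $T\subset G$ such that the edges $(o,to)$, $t\in T$, represent each orbit once. A word
$$\pi_0t_1\pi_1\cdots t_n\pi_n\qquad(\pi_i\in A^*,\ t_i\in T)$$
determines the path with $x_0=o$ and $x_i=\pi_0t_1\cdots\pi_{i-1}t_i\,o$.

Each edge starting at $o$ is $(o,\pi to)$ for a unique pair $(\pi,t)\in P\times T$. Consequently, given $k\in G$ and a path from $o$ to $ko$, there is exactly one word with that path, with value $k$, and with all $\pi_i$ irreducible under $R$. In the same way, the words $t\pi t'$ with $\pi$ irreducible correspond bijectively to orbits of two-edge paths.

For each of the finitely many such words $t\pi t'$ whose path is reducible, add one rule to $R$. Its right side is the word with the same value, with irreducible syllables $\pi_i$, whose path is the route.

A rule of $R$ leaves the path of a word unchanged, and an added rule performs a move on it. Termination follows from Theorem 3.1 and the termination of $R$. An irreducible word of value $k$ has irreducible syllables and an irreducible path. That path is the route from $o$ to $ko$, so the word is unique. ∎

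**Proof of Theorem A.** Let $X$ be the Cayley graph of $G$ for a finite, symmetric, ordered generating set $S$. The cells are the single vertices.

The *type of $h$ at $p$* is the function
$$B(1,4\delta)\to\mathbb Z,\qquad q\mapsto d(pq,h)-d(p,h).$$
There are finitely many types. For each type $\tau$ that occurs, choose $c_\tau\in G$ having type $\tau$ at $1$. Choose an integer $C\ge10\delta$ bounding all the lengths $|c_\tau|$, and put $L=100C$.

If $d(g,h)\le10L$, set $\nu(g,h)=h$. Otherwise walk from $g$ towards $h$, always using the least generator that decreases the distance to $h$. Let $p$ be the point reached after $8L$ steps, let $\tau$ be the type of $h$ at $p$, and set
$$\nu(g,h)=pc_\tau .$$
The map $\nu$ is equivariant. When $d(g,h)>10L$, its value depends only on $g$ and on the restriction of $d(\cdot,h)$ to $B(g,12L)$ modulo additive constants.

Conditions (R0) and (R1) are immediate, with marker $p$. For (R2), put $m=pc_\tau$ and suppose that $d(p,a)\ge15L$ and $(a|g)_p\ge3L$. Let $v\in B(a,12L)$. Then $(v|a)_p\ge3L$, so $(v|g)_p>\delta$. Since $(g|h)_p=0$, (H1) gives $(v|h)_p\le\delta$.

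The function $d(\cdot,h)-d(\cdot,m)$ is constant on $B=B(p,4\delta)$. Lemma 2.1 gives $(v|m)_p\le3\delta$. By (H2), geodesics from $v$ to $h$ and from $v$ to $m$ meet $B$. Thus
$$d(v,h)=\min_{q\in B}\big(d(v,q)+d(q,h)\big),\qquad d(v,m)=\min_{q\in B}\big(d(v,q)+d(q,m)\big).$$
So $d(\cdot,h)-d(\cdot,m)$ is constant on $B(a,12L)$. Moreover $d(a,h)\ge15L-\delta$ and $d(a,m)\ge15L-C$, and both exceed $10L$. Hence $\nu(a,h)=\nu(a,m)$, which proves (R2).

Apply Proposition 4.1 with $P=1$ and $A$ empty. The alphabet is $B(1,10L)\setminus\{1\}$, and left sides have length 2. By (3.2), a route between points at distance at most $20L$ has at most three edges. ∎

## 5. One peripheral subgroup

**Proposition 5.1.** *Let $G$ be finitely generated and hyperbolic relative to a torsion-free subgroup $P$. If $P$ has an FCRS, then so does $G$.*

We construct a routing whose cells are horoballs.

### The cusped graph

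Choose a finite symmetric generating set of $G$ containing one for $P$. The *cusped graph* $X$ has vertices $(k,i)\in G\times\mathbb N$, where $i$ is the *level*. Level $0$ is the Cayley graph of $G$. In addition, $(k,i)$ is joined to $(k,i+1)$, and to $(k\pi,i)$ for each nontrivial $\pi\in P$ of length at most $2^i$ in $P$. The graph is locally finite, and $G$ acts freely and transitively on each level.

By [GM, Theorem 3.25 and Lemma 3.26], $X$ is hyperbolic, and there is $i_0$ such that the horoballs $kP\times[i,\infty)$ are convex for all $i\ge i_0$.

Let $Z$ be convex, and let $u,w$ be within $K$ of $Z$. Then:

**(C1)** $(u|w)_p\ge d(p,Z)-K-3\delta$ for every $p$.

**(C2)** If $p$ lies on a geodesic from $u$ to $w$, more than $K+2\delta$ from both ends, then $d(p,Z)\le3\delta$.

To see this, take $\bar u,\bar w\in Z$ within $K$ of $u,w$. By (H2), $(\bar u|\bar w)_p\ge d(p,Z)-\delta$. By (2.1), $(u|\bar u)_p\ge\max\{d(p,Z),d(p,u)\}-K$, and similarly for $w$. Now (H1) gives (C1), and (H3) gives (C2).

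The cells will be the horoballs $kP\times[D,\infty)$, with $D\ge i_0$ chosen below. Distinct cells are at least $2D$ apart. Let $\hat d\le d$ be the pseudometric obtained by giving length zero to the edges of $X$ inside cells. Write $f_h(v)=\hat d(v,h)$.

**Lemma 5.2.** *There is an integer $r\ge10\delta$, depending only on $\delta$, with the following property. If $(v|w)_p\le3\delta$, then some $q\in B(p,r)$ satisfies $\hat d(v,w)=\hat d(v,q)+\hat d(q,w)$.*

*Proof.* We adapt the usual proof of the Morse lemma [BH, III.H.1.7]. Take a $\hat d$-shortest edge path from $v$ to $w$. Let $Y$ be the union of its vertices and the cells it meets. Every $q\in Y$ satisfies the equation. By (H2), it suffices to bound the greatest distance $R$ from $Y$ of a point $c$ on a $d$-geodesic from $v$ to $w$.

Take $y,z$ on this geodesic at distance $2R$ from $c$ on either side, stopping at the endpoints if necessary. Let $y',z'$ be nearest points of $Y$ to them. Then $\hat d(y',z')\le6R$. So $y$ and $z$ are joined, through $y'$ and $z'$, by a sequence of at most $14R+1$ steps whose points are all at least $R$ from $c$. Each step is an edge of $X$ or a jump inside a cell contained in $Y$.

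By convexity and (H2), consecutive points have Gromov product at least $R-\delta$ at $c$. Repeated bisection and (H1) give
$$0=(y|z)_c\ge R-\delta-\delta\lceil\log_2(14R+1)\rceil .$$
This bounds $R$ in terms of $\delta$. ∎

Fix $D=\max\{i_0,10r\}$. Say that $p$ is *deep* in a cell $y$ if $B(p,r)\subset y$. If $w\in h$ and $(v|w)_p\le3\delta$, the lemma gives
$$f_h(v)=\min_{q\in B(p,r)}\big(\hat d(v,q)+f_h(q)\big).\tag{5.1}$$
If in addition $p$ is deep in $y$, this reads
$$f_h(v)=f_y(v)+f_h(p).\tag{5.2}$$

The vertices that are not deep in any cell form finitely many orbits. On a finite ball there are finitely many integer 1-Lipschitz functions modulo constants. So there is an integer $C_0$ with the following property.

**(S)** If $p$ is not deep and $w$ lies in a cell $h$, then there is a point $w^*$ in a cell $m$ such that $d(p,w^*)\le C_0$ and both $d(\cdot,w)-d(\cdot,w^*)$ and $f_h-f_m$ are constant on $B(p,r)$.

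Put $C=C_0+12r$ and $L=100C$.

### Views

Let $B_g$ be the $12L$-neighbourhood of the cell $g$. Cells $h,h'$ have the *same view from $g$* if $f_h-f_{h'}$ is constant on $B_g$.

If $h$ meets $B_g$, then $f_h$ attains its minimum on $B_g$ exactly on $h\cap B_g$. So each view class has at most one member meeting $B_g$. The class of $g$ itself is $\{g\}$, since for $h\ne g$ the function $f_h$ decreases along some edge leaving $g$.

For $h\ne g$, a *ray from $g$ to $h$* is a $d$-shortest path from $g$ to $h$ followed by a vertical ray in $h$. Such a ray $\gamma$ satisfies $d(\gamma(t),g)=t$ for all $t$.

**Lemma 5.3.** *Let $h,h'\ne g$ have the same view from $g$, and let $\gamma,\gamma'$ be rays from $g$ to them.*

*(a) For $r\le t\le12L$, the points $\gamma(t),\gamma'(t)$ are within $2r$ of each other or within $2r$ of a common cell.*

*(b) For $t\in\{8L,11L\}$, they are within $12r$ of each other or deep in a common cell.*

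*Proof.* (a) Put $p=\gamma(t)$ and $p'=\gamma'(t)$, and assume $d(p,p')>2r$. Let $u,u'$ be the initial points of the rays. Take $T$ large, and let $w=\gamma(T)\in h$ and $w'=\gamma'(T)\in h'$.

By (C1), $(u|u')_p>\delta$, so $(u'|w)_p\le\delta$. If $(w|w')_p>2\delta$, then $(u'|w')_p\le2\delta$, and $p$ is within $3\delta$ of $\gamma'$. Comparing distances to $g$ then gives $d(p,p')\le6\delta$, which is false. So $(w|w')_p\le2\delta$.

Since $d(p,w')\ge T-t=d(p',w')$, we have $(p'|w')_p\ge\frac12d(p,p')>3\delta$. Hence $(p'|w)_p\le3\delta$. By (5.1) and its symmetric version,
$$f_h(p')-f_h(p)\ge\hat d(p,p')-2r,\qquad f_{h'}(p)-f_{h'}(p')\ge\hat d(p,p')-2r.$$
The left sides sum to zero, so $\hat d(p,p')\le2r$. A $\hat d$-shortest path from $p$ to $p'$ must meet a cell, since $d(p,p')>2r$. It meets only one, since $2D>2r$. This proves (a).

(b) Suppose $d(\gamma(t),\gamma'(t))>12r$. By (a), for $|s-t|\le5r$ the points $\gamma(s),\gamma'(s)$ are within $2r$ of a common cell $y$. Cells are at least $20r$ apart, so $y$ does not depend on $s$. Apply (C2) to both rays, with $K=4r$ and with $Z$ the part of $y$ of level at least $D+2r$. ∎

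*The stabilizer of a pair $(g,\Theta)$, where $\Theta\ne\{g\}$ is a view class from $g$, is trivial.* Indeed, let $\gamma$ be a ray from $g$ to a member of $\Theta$. The point $\gamma(3r)$ is more than $2r$ from every cell. By (a), each element of the stabilizer moves it by at most $2r$. So the stabilizer is finite, and it lies in a conjugate of the torsion-free group $P$. In particular, $G$ acts freely on ordered pairs of distinct cells.

### The routing

Put $\nu(g,g)=g$. On each other view class $\Theta$ from $g$, let $\nu(g,\cdot)$ be the constant $m$ defined as follows.

- **Case A:** $\Theta$ contains a cell within $10L$ of $g$. Let $m$ be that cell.
- **Case B:** otherwise. Choose $h_0\in\Theta$, a ray $\gamma_0$ from $g$ to $h_0$, and a point $w_0\in h_0$ on it. Put $p_0=\gamma_0(8L)$. If $p_0$ is deep, let $m$ be its cell. If not, obtain $m$ from (S) applied to $p_0$ and $w_0$.

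Since the pairs $(g,\Theta)$ have trivial stabilizers, the choices can be made equivariantly. Always $d(g,m)\le10L$. So (R0) holds, and the edges are exactly the pairs of distinct cells at distance at most $10L$. They form finitely many orbits, because the nearest points of such a pair have level $D$.

**Verification of (R1) and (R2).** Suppose $m=\nu(g,h)\ne h$. Take a ray $\gamma$ from $g$ to $h$, with initial point $u$, and a point $w\in h$ on it. The marker is $p=\gamma(11L)$ in Case A and $p=\gamma(8L)$ in Case B.

We have $d(g,h)>12L$ in Case A and $d(g,h)>10L$ in Case B. So $d(p,g)\ge8L$ and $d(p,h)\ge L$. By (C1) and (H3), $(u'|w')_p\le2\delta$ for all $u'\in g$ and $w'\in h$.

Put $\Sigma=\{v:(v|u)_p\ge2L\}$. If $a$ is as in (R2), then (C1) and (H1) give $(v|u)_p\ge3L-5\delta$ for all $v\in B_a$. Thus $B_a\subset\Sigma$. As $\nu(a,\cdot)$ depends only on the view from $a$, it remains to prove
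$$d(p,m)\le C,\qquad f_h-f_m\text{ is constant on }\Sigma.\tag{5.3}$$

For $v\in\Sigma$ we have $(v|w)_p\le\delta$. So (5.3) follows from (5.2) if $p$ is deep in $m$. This always happens in Case A, by Lemma 5.3(b), because at time $11L$ a ray from $g$ to $m$ is in $m$ at level at least $D+L$.

In Case B, Lemma 5.3(b) leaves only the possibility $d(p,p_0)\le12r$. Then $d(p,m)\le C$. Let $v\in\Sigma$. We compare $f_m$ with $f_{h_0}$, and then $f_{h_0}$ with $f_h$.

First, $(v|u)_{p_0}\ge2L-12r$ and $(u|\gamma_0(0))_{p_0}\ge8L-3\delta$. Hence $(v|w_0)_{p_0}\le\delta$. It follows that $f_{h_0}-f_m$ is constant on $\Sigma$: use (5.2) if $p_0$ is deep, and use (S), Lemma 2.1 and (5.1) otherwise.

Second, put $c=\gamma(7L)$, so that $(v|u)_c\ge L$. Comparing distances to $g$ gives $(p_0|w_0)_c\ge L$. Also $(p_0|w)_c\ge L-12r$, so $(w|w_0)_c>2\delta$. Since $(u|w)_c=0$, (H3) shows that $(v|w)_c$ and $(v|w_0)_c$ are at most $2\delta$. The function $f_h-f_{h_0}$ is constant on $B(c,r)\subset B_g$, so by (5.1) it is constant on $\Sigma$. This proves (5.3).

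**Finiteness of the rules.** Let $(x,y,z)$ be a path. Let $e,e'$ be points of $y$ nearest to $x$ and $z$ respectively. Both have level $D$.

Suppose $d(e,e')\ge50L$. Take $p$ on a geodesic between them, at least $25L$ from both. Apply (C2) to the part of $y$ of level at least $D+20L$. It shows that $p$ is deep in $y$ and at least $19L$ from $x$ and $z$. For $v\in B_x$ and $w\in z$, (C1) and (H3) then give $(v|w)_p\le2\delta$. By (5.2), $y$ and $z$ have the same view from $x$, so $\nu(x,z)=y$.

Thus reducible paths have $d(e,e')<50L$. By local finiteness they form finitely many orbits. Proposition 4.1 now proves Proposition 5.1. ∎

## 6. Merging peripheral subgroups

**Lemma 6.1.** *Let $G$ be finitely generated, torsion-free, and hyperbolic relative to nontrivial subgroups $P_1,\dots,P_k$, with $k\ge2$. Then $G$ is hyperbolic relative to $P,P_3,\dots,P_k$ for some subgroup $P\cong P_1*P_2$.*

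*Proof.* By [O2, Corollaries 1.7 and 4.5], applied twice, we may add two infinite cyclic subgroups $E,E'$ to the peripheral family. The enlarged family $\mathcal Q$ is almost malnormal [O1, Proposition 2.36]. It is therefore malnormal, because $G$ is torsion-free.

Fix a finite generating set $S$. Let $\Gamma$ be the Cayley graph for the disjoint union of $S$ and the sets $Q\setminus\{1\}$, $Q\in\mathcal Q$. An edge labelled in $Q$ belongs to a left coset of $Q$. Call it *isolated* in a cycle if no other edge of the cycle belongs to that coset. By [O1, Lemma 2.27] and the linear relative isoperimetric inequality, there is $M>0$ such that, in any cycle of length $\ell$, the labels of the isolated edges have total $S$-length at most $M\ell$.

Choose $e\in E$ and $e'\in E'$ of $S$-length at least $10M$, and call the letters $e^{\pm1},e'^{\pm1}$ *long*. Then:

$(*)$ *A cycle of length $\ell$ has at most $\ell/10$ long isolated edges.*

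Put $g=ee'$ and $P=\langle P_1,gP_2g^{-1}\rangle$. Spell each reduced word of $P_1*gP_2g^{-1}$ by writing $g\pi g^{-1}$ as $e\,e'\,\pi\,e'^{-1}e^{-1}$. Call subwords of these spellings, and paths labelled by them, *admissible*. Two consecutive letters come from different members of $\mathcal Q$, and at least one of them is long.

*Distinct edges of an admissible path belong to distinct cosets.* Otherwise take a closest offending pair, with $\ell\ge1$ edges between them. If $\ell=1$, a nontrivial element lies in two members of $\mathcal Q$, which is impossible. If $\ell\ge2$, close those $\ell$ edges into a cycle with at most one more edge, in the repeated coset. All $\ell$ are isolated and at least $\lfloor\ell/2\rfloor$ are long, contradicting $(*)$.

Now close an admissible path of length $\ell$ by a geodesic of length $\lambda$. By $(*)$,
$$\lfloor\ell/2\rfloor-\lambda\le(\ell+\lambda)/10.$$
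So nonempty admissible paths are not closed, and admissible paths are uniform quasigeodesics in $\Gamma$. This has three consequences.

- $P\cong P_1*P_2$.
- $P$ is relatively quasiconvex. Indeed, the vertices of a geodesic between elements of $P$ are uniformly $S$-close to the admissible path between them [O1, Proposition 3.15], and that path lies in $P\cup Pe\cup Pg$.
- An element of $P$ that is not conjugate in $P$ into a free factor has unbounded orbits on $\Gamma$. It is therefore not conjugate into a member of $\mathcal Q$.

The last fact and the malnormality of $\mathcal Q$ show that $P$ meets all conjugates of $P_3,\dots,P_k,E,E'$ trivially.

*$P$ is malnormal.* Suppose $x=hyh^{-1}$ with $x,y\in P\setminus\{1\}$. We must show $h\in P$, and we may conjugate $x$ and $y$ within $P$. If one of them is conjugate into a free factor, then so is the other, and the malnormality of $\mathcal Q$ gives $h\in P$.

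Otherwise take both to be cyclically reduced. Consider the cycle labelled $x^Nhy^{-N}h^{-1}$, with $h$ spelled in $S$. By symmetry we may assume that the $x$-side, of length $\ell$, is at least as long as the $y$-side. The $x$-side contains $\ell/3$ disjoint *pairs*, meaning subpaths labelled $ee'$ or $e'^{-1}e^{-1}$. Their midpoints lie in $Pe$. The midpoints of pairs on the $y$-side lie in $hPe$.

For large $N$, $(*)$ gives a pair on the $x$-side neither of whose edges is isolated. So both edges share their cosets with edges of the $y$-side. These two cosets meet exactly in the midpoint $v$ of the pair.

Suppose $j$ edges of the $y$-side lie between the two matching edges. They close up through $v$ to a cycle of length at most $j+2$, in which they are isolated. If $j\ge1$, then at least $\max\{1,\lfloor j/2\rfloor\}$ of them are long, because the two neighbours of a letter that is not long come from the same subgroup. This contradicts $(*)$. So $j=0$, and the matching edges form a pair with midpoint $v$. Hence $v\in Pe\cap hPe$ and $h\in P$.

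Yang's theorem [Ya, Theorem 1.1] says that $G$ is hyperbolic relative to any finite almost malnormal family of relatively quasiconvex subgroups whose members contain the given peripheral subgroups up to conjugacy. So $G$ is hyperbolic relative to $P,P_3,\dots,P_k,E,E'$. The hyperbolic groups $E,E'$ can be removed from the family [O1, Theorem 2.40]. ∎

**Proof of Theorem B.** Discard any trivial $P_i$. If none remain, apply Theorem A. Otherwise, repeated use of Lemma 6.1 makes $G$ hyperbolic relative to a single subgroup isomorphic to $P_1*\cdots*P_k$. That subgroup has an FCRS, so Proposition 5.1 applies. ∎

## 7. Three-manifolds

The extra free factor in [GL] arises from graphs of groups with more than one vertex. We show that a closed graph manifold virtually has a suitable splitting with only one vertex. The rewriting step follows the combination method of [GL]; we include a direct proof.

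**Lemma 7.1.** *Let $K=F\rtimes\langle s\rangle$, where $F$ is free of finite rank and $s$ has infinite order. Let $G$ be an HNN extension of $K$ with finitely many stable letters. Suppose that each associated subgroup $H$ satisfies $H\not\subset F$ and has $H\cap F$ finitely generated. Then $G$ has an FCRS.*

*Proof.* The alphabet consists of a basis of $F$, the letter $s$, the stable letters, and all their inverses. Take all free reductions as rules. For each letter $x$ of $F$ and $\varepsilon=\pm1$, add the rule $xs^{\varepsilon}\to s^{\varepsilon}w$, where $w$ spells $s^{-\varepsilon}xs^{\varepsilon}\in F$.

Let $t$ be a stable letter or its inverse, and let $H$ be the associated subgroup with $tHt^{-1}\subset K$. For $h\in H$, let $[h]$ be a word in the letters of $K$ representing $tht^{-1}$. The image of $H$ in $K/F=\mathbb Z$ is $n\mathbb Z$ for some $n>0$. Choose $h_0\in H$ mapping to $n$, and add
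$$ts^n\to[h_0]\,t\,u,\qquad ts^{-1}\to[h_0^{-1}]\,t\,s^{n-1}u',$$
where $u,u'$ are words in $F$ that make these rules valid.

For $0\le i<n$, the group $H_i=F\cap s^{-i}Hs^i$ is finitely generated. Write $\bar v$ for the shortlex least word in the coset $H_iv$. These words form a Schreier transversal. So only finitely many reduced words $v$ lie outside the transversal while all their proper prefixes lie in it: they correspond to the Schreier generators and their inverses. For each such $v$, add
$$ts^iv\to[s^iv\bar v^{-1}s^{-i}]\,t\,s^i\bar v .$$
The words $s^i\bar v$ represent the right cosets of $H$ in $K$ once each. So the irreducible words are exactly the usual normal forms for an HNN extension.

Suppose there is an infinite reduction. The number of stable letters is eventually constant. Count a rule beginning with $t$ as applied in the $K$-syllable following $t$, and consider the rightmost syllable in which infinitely many rules are applied. Eventually it receives no letters from the right.

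Its number of letters $s^{-1}$ then never increases, so it stabilizes. After that its number of letters $s$ stabilizes as well. Write the syllable as $w_0s^{\varepsilon_1}w_1\cdots s^{\varepsilon_m}w_m$, with each $w_j$ a word in $F$. Every further rule applied in it decreases $(w_0,\dots,w_m)$ lexicographically, comparing entries by shortlex. This is a contradiction. ∎

**Proof of Theorem C.** Gray and Linton [GL, §1] show that Theorem C follows from the case of closed orientable graph manifolds. The geometric ones are covered by [HS], so let $M$ be nongeometric. By [GS] we may replace $M$ by a finite cover.

By [KL, Lemma 2.1], we may assume that every Seifert piece is $\Sigma_v\times S^1$, where $\Sigma_v$ is an orientable surface of positive genus with nonempty boundary. On each gluing torus, the fibres of the two sides are linearly independent.

Choose a nonseparating simple closed curve in the interior of each $\Sigma_v$. Pass to the double cover defined by mod 2 intersection with the union of the vertical tori over these curves. Each piece has connected preimage, again a product, and each gluing torus has two lifts. So every edge of the new decomposition graph has a parallel twin.

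Choose a spanning tree of this graph, and cut along all tori outside the tree. The result is a connected irreducible manifold $N$. The tree contains at most one edge of each twin pair, so every piece has a boundary torus in $\partial N$.

We construct $\varphi:\pi_1N\to\mathbb Q$ taking the value $1$ on the fibre $z_v$ of every piece. On each torus of the tree, this requirement determines a homomorphism, since the two fibres are independent. The group of a piece is $F_v\times\langle z_v\rangle$. The boundary curves belonging to tree tori form part of a free basis of $F_v$, because at least one boundary curve is omitted. So the prescribed values extend over each piece. As $\pi_1N$ is a tree product, the extensions combine to give $\varphi$.

The image of $\varphi$ is infinite cyclic. Let $F$ be its kernel. Since $\varphi$ is nonzero on every vertex group and edge group, $F$ acts on the Bass–Serre tree with finite quotient. Its vertex stabilizers are isomorphic to finite-index subgroups of the groups $F_v$. Hence $F$ is finitely generated.

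By Stallings' fibration theorem [St], $N$ fibres over the circle with fibre group $F$. The fibre has boundary, so $F$ is free. Each boundary torus group contains a Seifert fibre, so it is not contained in $F$ and meets $F$ in a cyclic group. The group of our closed manifold is an HNN extension of $\pi_1N=F\rtimes\mathbb Z$ along these torus groups, and Lemma 7.1 applies. ∎

The corresponding questions for all automatic groups and all one-relator groups [DDM, Problems 2.8 and 2.9] are not settled here.
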